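# Explicit sections of $\ell_1^N$ with distortion $O(\sqrt{\log\log N})$, and deterministic near-optimal recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\eta>0$ we construct, in deterministic polynomial time, a subspace of $\mathbb R^N$ of dimension at least $(1-\eta)N$ on which the $\ell_1$ and $\ell_2$ norms are proportional up to a factor $O(\sqrt{\log\log N})$. The best previous bound was $(\log N)^{O(\log\log\log N)}$. For every codimension $m$, we also construct explicit subspaces attaining the Kashin–Garnaev–Gluskin bound up to a power of $\log N$. This gives deterministic matrices with $k\,\mathrm{polylog}\,N$ rows for which $\ell_1$ minimization has the $\ell_2/\ell_1$ recovery guarantee. The proofs adapt the dual certificates of Candès and Tao.

## 1. Introduction

The *distortion* of a subspace $X\subseteq\mathbb R^N$ is
$$\Delta(X)=\max_{0\ne x\in X}\frac{\sqrt N\,\|x\|_2}{\|x\|_1}.$$
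Figiel, Lindenstrauss and Milman [FLM] and Kashin [K] showed that random subspaces of proportional dimension have bounded distortion. More generally, Kashin [K] and Garnaev and Gluskin [GG] showed that on a random subspace of codimension $m<N$,
$$\|x\|_2\le C\min\Big\{1,\sqrt{\log(eN/m)/m}\Big\}\,\|x\|_1. \tag{1}$$
Up to the constant, no subspace of codimension $m$ does better [GG].

Constructing such subspaces explicitly is a long-standing problem. See [Sz, §4], the references in [GLR], and [Bh] for a recent mention. As in [GLR], *explicit* means computable deterministically in time $N^{O(1)}$. Logarithms are to base 2.

### Previous results

To my knowledge, the best previous results are the following.

* **Proportional dimension.** Guruswami, Lee and Razborov [GLR] obtain codimension $\eta N$ and distortion $(\eta^{-1}\log\log N)^{O(\log\log N)}$. For fixed $\eta$ this is $(\log N)^{O(\log\log\log N)}$.
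* **Smaller dimension.** Indyk [I1] obtains distortion $1+o(1)$ in dimension $N/2^{(\log\log N)^{O(1)}}$.
* **Few random bits.** Guruswami, Lee and Wigderson [GLW] obtain proportional dimension and distortion $2^{O(1/\gamma)}$ from $N^\gamma$ random bits. See also [IS].
* **Recovery through restricted isometries.** Explicit restricted isometries with $m$ rows give the $\ell_2/\ell_1$ guarantee for sparsity $k$ up to about $\sqrt m$ [D]. When $N$ is close to $m$, Bourgain et al. [BDFKK] reached $k=m^{1/2+\varepsilon_0}$, and Kümmerle and Mixon [KM] recently reached $k=m^{2/3-o(1)}$.
* **Recovery through expanders.** Explicit matrices with close to $k$ rows are known for exactly sparse signals [I2] and for the weaker $\ell_1/\ell_1$ guarantee [BGIKS].

### New results

**Theorem 1.** Fix $\eta\in(0,1)$.

(a) For every $N\ge4$ there is an explicit matrix $A$ with $N$ columns, at most $\eta N$ rows and entries in $\{0,\pm1\}$ such that
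$$\Delta(\ker A)\le C_\eta\sqrt{\log\log N}.$$

(b) For each fixed $\gamma\in(0,1]$, a polynomial-time algorithm using $N^\gamma$ random bits outputs a matrix of the same format with $\Delta(\ker A)\le C_\eta\sqrt{\log(2/\gamma)}$, with probability $1-o(1)$.

**Theorem 2.** There is an absolute constant $C$ such that the following holds with $L=(\log N)^C$. For all $N\ge4$ and $1\le m\le N$ there is an explicit matrix $A$ with at most $m$ rows, and columns of Euclidean norm at most 1, such that
$$\|x\|_2\le L\Big(\|Ax\|_2+\frac{\|x\|_1}{\sqrt m}\Big)\qquad\text{for all }x\in\mathbb R^N.$$

Write $\sigma_k(x)_1$ for the $\ell_1$ distance from $x$ to the $k$-sparse vectors.

**Corollary 3.** Let $A$ be as in Theorem 2 and let $1\le k\le m/(16L^2)$. Suppose $\|y-Ax\|_2\le\varepsilon$. If $x^\sharp$ minimizes $\|z\|_1$ subject to $\|y-Az\|_2\le\varepsilon$, then
$$\|x-x^\sharp\|_2\le \frac{\sigma_k(x)_1}{\sqrt k}+4L\varepsilon .$$

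Theorem 2 and Corollary 3 settle, up to logarithmic factors and for all parameters, the explicit version of (1) and the problem of deterministic $\ell_2/\ell_1$ recovery. Theorem 1(a) falls short of bounded distortion by the factor $\sqrt{\log\log N}$, and removing that factor remains open. Our matrices are not claimed to be restricted isometries.

### The idea

Candès and Tao [CT, §1.6 and §3.1] analyze random measurements by extending a sparse vector $v$ to a vector $w$ in the row space whose error $w-v$ is spread out. For $x$ in the kernel,
$$\langle v,x\rangle=\langle v-w,x\rangle ,$$
and the right side can be bounded in terms of $\|x\|_1$.

To bound distortion, we do not need to extend every sparse vector. It is enough to extend *some* vector that correlates with $x$. We may therefore hash the large coordinates of $x$ into buckets, discard the overloaded buckets, and use an explicit partial Fourier matrix inside each remaining bucket.

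Hashing into buckets and imposing local constraints are ideas from [I1] and [GLR]. The analysis in [GLR] passes from each of $O(\log\log N)$ scales to the next, so its losses multiply. Here each scale has its own certificate, and the certificates are added. A suitable choice of signs makes them add as if they were orthogonal.

## 2. Cited tools

Distances between distributions are total variation distances. A distribution has *min-entropy* at least $k$ if each value has probability at most $2^{-k}$.

**(T1) Small-bias sets [AGHP].** For every $p$ and every power $b$ of 4, one can compute in time $\mathrm{poly}(p,b)$ a list $g_1,\dots,g_b\in\mathbb F_2^p$ with
$$\Big|\frac1b\sum_i(-1)^{\langle g_i,u\rangle}\Big|\le \frac p{\sqrt b}\qquad(u\neq0).$$
Hence averaging over the translations by $g_i$ has $\ell_2$ operator norm at most $p/\sqrt b$ on functions of mean zero.

**(T2) Extractors [GUV].** For all $1\le k\le p$ there is a polynomial-time map $\mathrm{Ext}:\{0,1\}^p\times\{0,1\}^{O(\log 2p)}\to\{0,1\}^{k'}$, with $k'\ge0.99k$, having the following property. If $Z$ has min-entropy at least $k$ and $Y$ is an independent uniform seed, then $\mathrm{Ext}(Z,Y)$ is within $1/64$ of uniform. Discarding output bits preserves this property.

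**(T3) Dispersers [TUZ].** There is an absolute integer $c$ with the following property. Let $N=2^n\ge4$, $P=n^c$, and let $s\le N$ be a power of 2. There is an explicit bipartite graph with $N$ left vertices of degree at most $P$ and $M_s\ge s/P$ right vertices, in which every set of $s$ left vertices has at least $M_s/2$ neighbors.

**(T4) Character sums [LN, Theorems 5.11 and 5.41].** Let $\chi$ be a multiplicative character of $\mathbb F_q$ of order $e>1$, with $\chi(0)=0$. Its Gauss sum against a nontrivial additive character has modulus $\sqrt q$. If a monic polynomial $P$ is not an $e$-th power and has at most four distinct roots in its splitting field, then Weil's bound gives $|\sum_y\chi(P(y))|\le3\sqrt q$.

**(T5) Kashin's theorem for sign matrices** ([K, GG]; see [GLR, §2.3]). For fixed $\theta\in(0,1)$, the kernel of a random $\lfloor\theta b\rfloor\times b$ sign matrix has distortion at most $K(\theta)$ with probability $1-o(1)$ as $b\to\infty$.

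## 3. Four lemmas

### 3.1 An explicit local extension

Let $q$ be a power of 4, let $R$ divide $q-1$, and assume $R\le q^{1/4}$. Let $\Omega$ be the subgroup of index $R$ in $\mathbb F_q^*$, and put $\psi(y)=(-1)^{\mathrm{Tr}\,y}$. Define
$$F(\xi,u)=q^{-1/2}\psi(\xi u)\qquad(\xi\in\Omega,\ u\in\mathbb F_q).$$
The rows of $F$ are orthonormal. Put $Q=RF^{\mathsf T}F-I$.

**Lemma 4.** If $v\in\mathbb R^{\mathbb F_q}$ has at most $q^{1/4}$ nonzero entries, then
$$R\|Fv\|_2^2\le2\|v\|_2^2,\qquad \|Qv\|_4\le2Rq^{-1/4}\|v\|_2 .$$

*Proof.* On $\mathbb F_q^*$ we have $R1_\Omega=\sum_{\chi^R=1}\chi$. Writing $g(\chi)$ for the Gauss sum, we get
$$Q(y,u)=\frac1q\Big(-1+\sum_{\chi^R=1,\ \chi\ne1}g(\chi)\,\overline\chi(y+u)\Big). \tag{2}$$
So $|Q(y,u)|\le R/\sqrt q$. Also $\|v\|_1^2\le q^{1/4}\|v\|_2^2$. Hence $|v^{\mathsf T}Qv|\le\|v\|_2^2$, which proves the first bound.

For a character $\chi$ of order $e>1$,
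$$\sum_y\Big|\sum_uv_u\chi(y+u)\Big|^4=\sum_{u_1,\dots,u_4}v_{u_1}v_{u_2}v_{u_3}v_{u_4}\sum_y\chi\big((y+u_1)(y+u_2)(y+u_3)^{e-1}(y+u_4)^{e-1}\big).$$
If some value occurs exactly once among the $u_i$, the polynomial is not an $e$-th power, so (T4) applies. Otherwise the indices pair up in one of three ways. The total is therefore at most
$$3\sqrt q\,\|v\|_1^4+3q\|v\|_2^4\le6q\|v\|_2^4.$$
By (2) and the triangle inequality,
$$\|Qv\|_4\le q^{-3/4}\|v\|_1+(R-1)q^{-1/2}(6q)^{1/4}\|v\|_2\le2Rq^{-1/4}\|v\|_2.\qquad\blacksquare$$

### 3.2 Hashing dense sets

The next lemma combines (T2) with the high-min-entropy technique of [GW, RVW].

**Lemma 5.** There is an absolute constant $c_0\ge1$ such that the following holds for large $n$. Let $D$ be a power of 2 with $n^{c_0}\le D\le 2^n$. Let $a$ be an integer with $25\log n\le a\le n$, and put $t=\min(n,\lceil1.1a\rceil)$. There is an explicit map
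$$E:\{0,1\}^n\times[D]\to\{0,1\}^{n-t}$$
such that $E(Z,r)$ is within $1/4$ of uniform whenever $Z$ has min-entropy at least $n-a$ and $r$ is independent and uniform.

*Proof.* It suffices to use $O(\log n)$ seed bits and ignore the rest. The case $t=n$ is trivial. If $t<n\le5a$, use (T2) directly, since $0.99(n-a)\ge n-1.04a\ge n-t$.

Now let $5a<n$. Write $Z=(Z_1,Z_2)$ with $Z_1\in G=\mathbb F_2^{n-5a}$ and $Z_2\in\{0,1\}^{5a}$. Take $\mathrm{Ext}$ from (T2) with $p=5a$ and $k=4a-6$. Since $a\ge100$, we have $0.99(4a-6)\ge 3.9a$. So we can truncate its output to $5a-t\ge2a$ bits.

*Claim.* For every source $Z$ of min-entropy at least $n-a$, the pair $(Z_1,\mathrm{Ext}(Z_2,Y))$ is within $1/32$ of $Z_1$ paired with an independent uniform string.

Indeed, the values of $Z_1$ with probability below $2^{-6}/|G|$ have total probability at most $1/64$. Conditioned on any other value, $Z_2$ has min-entropy at least $4a-6$, and (T2) applies.

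Take a list $g:\{0,1\}^{2a}\to G$ from (T1). It has bias at most $n2^{-a}$. Using independent seeds $Y_1,Y_2$, set
$$Z_1'=Z_1+g\big(\text{first $2a$ bits of }\mathrm{Ext}(Z_2,Y_1)\big),\qquad E=\big(Z_1',\mathrm{Ext}(Z_2,Y_2)\big).$$

Each value of $Z_1$ has probability at most $2^a/|G|$, so its probability vector has $\ell_2$ norm at most $(2^a/|G|)^{1/2}$. If the argument of $g$ were uniform and independent of $Z_1$, then (T1) and Cauchy–Schwarz would put $Z_1'$ within $\frac12n2^{-a/2}\le1/32$ of uniform. By the claim, the actual $Z_1'$ is within $1/16$ of uniform.

For fixed $Y_1$, the map $(Z_1,Z_2)\mapsto(Z_1',Z_2)$ is a bijection. So $(Z_1',Z_2)$ has min-entropy at least $n-a$, and it is independent of $Y_2$. A second use of the claim puts $E$ within $3/32$ of uniform. $\blacksquare$

### 3.3 Choosing signs

The next lemma uses the upper barrier method of Batson, Spielman and Srivastava [BSS]. Its bound does not depend on the number of matrices.

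**Lemma 6.** Let $\Phi_1,\dots,\Phi_T$ be rational matrices with $N$ columns, each of operator norm at most 1, with at most $N$ rows in total. Let $\delta\in(0,1)$ be rational. In deterministic polynomial time one can find diagonal sign matrices $\Sigma_1,\dots,\Sigma_T$ and a set $U\subseteq[N]$, with $|U|\ge(1-\delta)N$, having the following property. The vertical stack of the matrices $\Phi_i\Sigma_i$, restricted to the columns in $U$, has operator norm at most $2/\sqrt\delta$.

*Proof.* Taking $T$ columns of a Sylvester–Hadamard matrix gives a list of at most $2T$ vectors $\epsilon\in\{\pm1\}^T$ with $\mathbb E\,\epsilon_i\epsilon_j=0$ for $i\ne j$. Let $c(u,\epsilon)$ be the stack of the vectors $\epsilon_i\Phi_ie_u$. Then
$$\sum_{u}\mathbb E_\epsilon\,c(u,\epsilon)c(u,\epsilon)^{\mathsf T}=\bigoplus_i\Phi_i\Phi_i^{\mathsf T}\preceq I. \tag{3}$$

We add indices $u$ to $U$ one at a time, each with its own sign vector. Let $Y$ be the sum of $cc^{\mathsf T}$ over the columns chosen so far. We maintain a number $z$ such that
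$$Y\prec zI,\qquad \Psi:=\mathrm{tr}(zI-Y)^{-1}\le\delta N/2 .$$
Initially $Y=0$ and $z=2/\delta$.

Suppose more than $\delta N$ indices remain. Put $\beta=2/(\delta N)$ and $W=((z+\beta)I-Y)^{-1}$. Diagonalizing $Y$ shows that $\Psi-\mathrm{tr}\,W\ge\beta\,\mathrm{tr}\,W^2$. Define
$$\mathrm{cost}(c)=\frac{c^{\mathsf T}W^2c}{\Psi-\mathrm{tr}\,W}+c^{\mathsf T}Wc .$$
By (3),
$$\sum_u\mathbb E_\epsilon\,\mathrm{cost}(c(u,\epsilon))\le1/\beta+\mathrm{tr}\,W\le\delta N.$$
Costs are nonnegative, so some remaining $u$ and some $\epsilon$ give a column $c$ of cost less than 1. Choose it.

Since $c^{\mathsf T}Wc<1$, we have $Y+cc^{\mathsf T}\prec(z+\beta)I$. The Sherman–Morrison formula gives
$$\mathrm{tr}\big((z+\beta)I-Y-cc^{\mathsf T}\big)^{-1}=\mathrm{tr}\,W+\frac{c^{\mathsf T}W^2c}{1-c^{\mathsf T}Wc}\le\Psi .$$
So the invariant holds with $z+\beta$ in place of $z$.

There are at most $N$ steps, so at the end $Y\prec(4/\delta)I$. Set the signs outside $U$ to $+1$. All numbers involved are rationals of polynomial bit length. $\blacksquare$

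### 3.4 From an $\ell_4$ bound to an $\ell_1$ bound

We use a Tanner-type subspace, as in [GLR, GLW]. Let $N=2^n$, let $b\le N$ be a power of 4, and let $V\subseteq\mathbb R^b$ have distortion at most $K$. Let $G$ be the $\mathbb F_2$-vector space of size $N/b$, and take $g_1,\dots,g_b\in G$ from (T1). Identify $[N]$ with $G\times[b]$. For $\alpha,\beta\in G$ put
$$x_\alpha=(x(\alpha,i))_{i\le b},\qquad x^\beta=(x(\beta+g_i,i))_{i\le b}.$$
Each of these two families partitions the coordinates. Define
$$T(V)=\{x\in\mathbb R^N:\ x_\alpha\in V\text{ and }x^\beta\in V\text{ for all }\alpha,\beta\in G\}.$$

**Lemma 7.** For all $x\in T(V)$ and $f\in\mathbb R^N$,
$$|\langle f,x\rangle|\le K^2\|f\|_2\frac{\|x\|_1}{\sqrt N}+K\sqrt n\,(N/b)^{1/4}\|f\|_4\|x\|_2 .$$

*Proof.* Put $\phi(\alpha)=\|f_\alpha\|_2^2$ and $p(\beta)=\frac1b\sum_i\phi(\beta+g_i)$. The mean of $p$ is $\bar p=b\|f\|_2^2/N$. By Cauchy–Schwarz and $x_\alpha\in V$,
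$$|\langle f,x\rangle|\le\frac K{\sqrt b}\sum_\alpha\sqrt{\phi(\alpha)}\,\|x_\alpha\|_1=\frac K{\sqrt b}\sum_\beta\sum_i\sqrt{\phi(\beta+g_i)}\,|x^\beta(i)|\le K\sum_\beta\sqrt{p(\beta)}\,\|x^\beta\|_2 .$$

Now use $\sqrt p\le\sqrt{\bar p}+\sqrt{|p-\bar p|}$. Since $x^\beta\in V$, the first part contributes at most $K^2\sqrt{\bar p/b}\,\|x\|_1$. This is the first term of the lemma.

The second part contributes at most $K\|p-\bar p\|_1^{1/2}\|x\|_2$. By (T1) and $\|\phi\|_2\le\sqrt b\,\|f\|_4^2$,
$$\|p-\bar p\|_1\le\sqrt{N/b}\cdot\frac n{\sqrt b}\,\|\phi\|_2\le n\sqrt{N/b}\,\|f\|_4^2 .$$
This gives the second term. $\blacksquare$

## 4. The multiscale certificate

**Proposition 8.** Fix a rational $\delta\in(0,1)$, and let $N=2^n$ with $n\ge n_0(\delta)$. Let $D$ be a power of 2 with $n^{c_0}\le D\le N^{1/100}$, and put $\kappa=\lceil\log(n/\log D)\rceil$. There is an explicit system of at most $2\delta N$ homogeneous linear equations, with coefficients in $\{0,\pm1\}$, having the following property. For every solution $x\in\mathbb R^N$ with $\|x\|_2=1$ there is $f\in\mathbb R^N$ with
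$$\langle f,x\rangle\ge\frac16,\qquad\|f\|_2\le\frac{33\sqrt\kappa}{\delta},\qquad\|f\|_4\le D^{14}N^{-1/4}.$$

*Proof.* **Step 1: parameters.** Let $h$ be the least even integer with $2^h\ge32\kappa D/\delta$, and put $R=2^h-1$. For large $n$,
$$16\kappa D/\delta\le R\le128\kappa D/\delta,\qquad 32D\le2^h\le D^2. \tag{4}$$
In particular $25\log n\le25h\le n$.

Put $a_1=n$ and $a_{j+1}=\lfloor0.9a_j\rfloor$. Let $J$ be the last index with $a_J\ge25h$. Since $\kappa\ge7$,
$$J\le1+\frac{\kappa}{\log(10/9)}\le7\kappa\le 2^h.$$

For $j\le J$, let $t_j$ and $E_j$ be given by Lemma 5 with $a=a_j$. The map $E_j$ has $M_j=2^{n-t_j}$ possible outputs. Let $q_j$ be the largest power of $2^h$ not exceeding $2^{t_j}$. Then $q_j$ is a power of 4, $R$ divides $q_j-1$, and
$$2^{-h}N\le q_jM_j\le N,\qquad q_j\ge2^{a_j-h}\ge R^4. \tag{5}$$
Let $F_j$ be the matrix of §3.1 with parameters $q_j$ and $R$.

**Step 2: the equations.** Fix $j\le J$ and $r\in[D]$, and identify $[N]$ with $\{0,1\}^n$. Cut each fiber of $E_j(\cdot,r)$ into *pieces* of size $q_j$, with at most one smaller piece per fiber. There are at most $N/q_j+M_j\le2N/q_j$ pieces.

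Let $\Phi_{jr}$ be block diagonal with respect to these pieces, where the block of a piece $B$ consists of the first $|B|$ columns of $F_j$. Then $\|\Phi_{jr}\|\le1$, and $\Phi_{jr}$ has at most $2N/R$ rows. By (4), the total number of rows is at most $2NJD/R\le\delta N$.

Apply Lemma 6 to all the $\Phi_{jr}$. It gives matrices $A_{jr}=\Phi_{jr}\Sigma_{jr}$ and a set $U$. Our system is
$$A_{jr}x=0\quad(j\le J,\ r\in[D]),\qquad x_u=0\quad(u\notin U).$$
It has at most $2\delta N$ equations. After rescaling the rows, the coefficients lie in $\{0,\pm1\}$.

**Step 3: a vector correlated with $x$.** Let $x$ be a solution with $\|x\|_2=1$. Rank its coordinates by decreasing magnitude. For $1\le i\le n$, let $S_i$ be the set of coordinates with rank in $[2^{n-i},2^{n-i+1})$, so that $|S_i|=2^{n-i}$. Put $\tau_i=\min_{u\in S_i}|x_u|$.

For $i\ge2$, the $2|S_i|$ entries on $S_{i-1}$ have magnitude at most $\tau_i$. The entry of rank $N$ has magnitude at most $\tau_1$, and the largest entry has magnitude $\tau_n$. Hence
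$$\frac13\le\sum_i|S_i|\tau_i^2\le1. \tag{6}$$

Let $j\le J$ and $a_{j+1}<i\le a_j$. Call an output of $E_j$ *heavy for $i$* if it has more than $2D|S_i|/M_j$ preimages in $S_i\times[D]$. Let $\pi$ be the fraction of $S_i\times[D]$ that is mapped to heavy outputs. The heavy outputs have uniform measure at most $\pi/2$, so Lemma 5 gives $\pi/2\le1/4$. Therefore the sets
$$S_{i,r}=\{u\in S_i:\ E_j(u,r)\text{ is not heavy for }i\}$$
satisfy $\frac1D\sum_r|S_{i,r}|\ge|S_i|/2$.

Define
$$v_{jr}=\sum_{a_{j+1}<i\le a_j}\tau_i\,\mathrm{sgn}(x)1_{S_{i,r}},\qquad v_0=\sum_{i\le a_{J+1}}\tau_i\,\mathrm{sgn}(x)1_{S_i},\qquad v=v_0+\frac1D\sum_{j,r}v_{jr}.$$
By (6),
$$\langle v,x\rangle\ge\frac16,\qquad\|v\|_2\le1,\qquad\sum_j\|v_{jr}\|_2^2\le1\ \text{ for each }r. \tag{7}$$

**Step 4: local estimates.** Let $B$ be a piece for $(j,r)$, and let $a_{j+1}<i\le a_j$. Since $B$ lies in one fiber,
$$|B\cap S_{i,r}|\le2D|S_i|/M_j=2D\,2^{t_j-i}.$$
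Every such $i$ exceeds $0.9a_j$. Summing over $i$, the number of nonzero entries of $v_{jr}$ in $B$ is at most
$$4D\,2^{t_j-0.9a_j}\le8D\,2^{0.2a_j}\le2^{h+0.2a_j}\le2^{(a_j-h)/4}\le q_j^{1/4}.$$
The third inequality uses $a_j\ge25h$. By (6) we also have $\|v_{jr}1_B\|_2^2\le2D/M_j$.

Put $Q_{jr}=RA_{jr}^{\mathsf T}A_{jr}-I$. This matrix is block diagonal. Each block is a principal submatrix of $RF_j^{\mathsf T}F_j-I$, conjugated by signs. Applying Lemma 4 on every piece gives
$$R\|A_{jr}v_{jr}\|_2^2\le2\|v_{jr}\|_2^2. \tag{8}$$
Together with (4), (5) and (7), Lemma 4 also gives
$$\|Q_{jr}v_{jr}\|_4^4\le\frac{16R^4}{q_j}\sum_B\|v_{jr}1_B\|_2^4\le\frac{32DR^4}{q_jM_j}\le\frac{2^{6h}}N. \tag{9}$$

**Step 5: the certificate.** Set
$$w=\frac RD\sum_{j,r}A_{jr}^{\mathsf T}A_{jr}v_{jr},\qquad f=1_U\cdot(v-w).$$
The vector $x$ is supported on $U$ and is orthogonal to $w$. So $\langle f,x\rangle=\langle v,x\rangle\ge1/6$.

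For the $\ell_2$ bound, let $A$ be the stack of the $A_{jr}$. Then $w=A^{\mathsf T}y$ with $y=(\frac RDA_{jr}v_{jr})_{j,r}$. By (8), (7) and (4),
$$\|y\|_2^2\le\frac{2R}{D^2}\sum_{j,r}\|v_{jr}\|_2^2\le\frac{2R}D\le\frac{256\kappa}\delta .$$
Lemma 6 gives $\|1_Uw\|_2\le(2/\sqrt\delta)\|y\|_2\le32\sqrt\kappa/\delta$. Hence $\|f\|_2\le33\sqrt\kappa/\delta$.

For the $\ell_4$ bound, note that
$$v-w=v_0-\frac1D\sum_{j,r}Q_{jr}v_{jr}.$$
For $i\le a_{J+1}<25h$ we have $\tau_i^2\le1/|S_i|\le2^{25h}/N$. Since $\|v_0\|_2\le1$, it follows that $\|v_0\|_4^4\le2^{25h}/N$. Using (9) and $J\le2^h$,
$$\|f\|_4\le\big(2^{25h/4}+J\,2^{3h/2}\big)N^{-1/4}\le2^{7h}N^{-1/4}\le D^{14}N^{-1/4}.\qquad\blacksquare$$

## 5. Proof of Theorem 1

We may assume that $N$ is large. We may also assume $N=2^n$: for other $N$, build the matrix for the next power of 2 with $\eta/2$ in place of $\eta$, and delete the extra columns. This does not increase the distortion of the kernel. Fix a positive rational $\delta\le\eta/4$.

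Let $D$ be as in Proposition 8, and let $b$ be a power of 4 with $D^{60}\le b\le N$. Suppose $V\subseteq\mathbb R^b$ is defined by at most $\delta b$ equations with coefficients in $\{0,\pm1\}$. Suppose also that $\Delta(V)\le K$, where $K$ depends only on $\delta$.

Let $X$ be the intersection of $T(V)$ with the solution space of Proposition 8. It is defined by at most $4\delta N\le\eta N$ equations with coefficients in $\{0,\pm1\}$. For a unit vector $x\in X$, Proposition 8 and Lemma 7 give
$$\frac16\le\frac{33K^2\sqrt\kappa}{\delta}\cdot\frac{\|x\|_1}{\sqrt N}+\frac{K\sqrt n}{D}.$$
Since $D\ge n$, the last term is at most $1/12$ for large $n$. Therefore
$$\Delta(X)\le\frac{396K^2}{\delta}\sqrt{\lceil\log(n/\log D)\rceil}. \tag{10}$$
It remains to choose $D$, $b$ and $V$.

**Part (a).** Let $D$ be the least power of 2 that is at least $n^{c_0}$. Let $b_0$ be the largest power of 4 not exceeding $\sqrt n$. There is an absolute integer $\ell$ such that $b=b_0^\ell$ satisfies $D^{60}\le b\le N$ for all large $n$.

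There are at most $2^{b_0^2}\le N$ sign matrices of size $\lfloor\delta b_0/\ell\rfloor\times b_0$. Search them all, and choose one whose kernel $V_0$ has the least distortion. By (T5), $\Delta(V_0)\le K(\delta/\ell)$.

This search takes polynomial time. Indeed, the distortion of a kernel is attained at a vertex $x$ of its intersection with the unit $\ell_1$ ball. The kernel vectors supported in $\mathrm{supp}\,x$ form a line. Otherwise some nonzero such vector $z$ would be orthogonal to $\mathrm{sgn}(x)$, and both $x\pm\varepsilon z$ would lie in the polytope for small $\varepsilon$. So the squared distortion can be computed exactly by enumerating the $2^{b_0}$ supports.

Following [IS], take $V=V_0^{\otimes\ell}$. It is defined by requiring every axis-parallel line of a $b_0\times\dots\times b_0$ array to lie in $V_0$. This uses at most $\delta b$ equations.

Distortion is submultiplicative under tensor products. To see this, let $z$ be a $p\times p'$ matrix with columns in $W$ and rows in $W'$. By Minkowski's inequality, with all norms taken entrywise,
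$$\|z\|_2\le\frac{\Delta(W)}{\sqrt p}\Big(\sum_j\Big(\sum_i|z_{ij}|\Big)^2\Big)^{1/2}\le\frac{\Delta(W)}{\sqrt p}\sum_i\|z_{i\cdot}\|_2\le\frac{\Delta(W)\Delta(W')}{\sqrt{pp'}}\|z\|_1 .$$
Thus $\Delta(V)\le K(\delta/\ell)^\ell$, and (10) gives $\Delta(X)\le C_\eta\sqrt{\log n}$.

**Part (b).** Let $b$ be the largest power of 4 not exceeding $N^{\gamma/2}$. Let $D$ be the largest power of 2 not exceeding $b^{1/60}$. For large $n$ we have $n^{c_0}\le D\le N^{1/100}$ and $\log D\ge\gamma n/200$.

Let $V$ be the kernel of a random $\lfloor\delta b\rfloor\times b$ sign matrix. This uses at most $\delta N^\gamma\le (N/2)^\gamma$ random bits, which also covers the rounding of $N$ to a power of 2. The result follows from (T5) and (10). $\blacksquare$

## 6. All codimensions

Here logarithmic losses are allowed, so it is enough to certify one coordinate in each bucket.

*Proof of Theorem 2.* By deleting columns, we may assume $N=2^n$. Take $P$ from (T3) and put $m'=m/(8P(n+1))$. If $m'<1$, then $A=0$ works for a large enough $C$, because $\|x\|_2\le\|x\|_1$. So assume $m'\ge1$.

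For each power of two $s\le m'$, let $b_s$ be the power of 4 in $[m'/s,\,4m'/s)$. Take $g_1,\dots,g_{b_s}\in\mathbb F_2^n$ from (T1), and define the $b_s\times N$ matrix
$$H_s(i,u)=b_s^{-1/2}(-1)^{\langle g_i,u\rangle}.$$
Its columns are unit vectors. Distinct columns have inner product at most $\mu_s=n\sqrt{s/m'}$ in absolute value.

Take the disperser of (T3) for $s$, and call the neighborhoods of its $M_s$ right vertices *buckets*. Since $s$ left vertices have at most $sP$ neighbors, $M_s\le2sP$. Let $A_s$ be the matrix of the map
$$x\mapsto\big(H_s(x1_B)\big)_{B\text{ a bucket}}.$$
It has $M_sb_s\le8Pm'$ rows. The stack $A'$ of all the $A_s$ therefore has at most $m$ rows, and its columns have squared norm at most $P(n+1)$. Put $A=A'/(P(n+1))$.

Let $x\in\mathbb R^N$, and let $x_s^*$ be its $s$-th largest magnitude. For $u\in B$, pairing $H_s(x1_B)$ with column $u$ of $H_s$ gives
$$|x_u|\le\|H_s(x1_B)\|_2+\mu_s\|x1_B\|_1 .$$
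At least $M_s/2$ buckets contain one of the $s$ largest coordinates. Sum the inequality over these buckets. Each coordinate lies in at most $P$ buckets, so
$$\frac{M_s}2\,x_s^*\le\sqrt{M_s}\,\|A_sx\|_2+\mu_sP\|x\|_1 .$$
Since $M_s\ge s/P$, we obtain
$$\sqrt s\,x_s^*\le2\sqrt P\,\|A'x\|_2+2nP^2\frac{\|x\|_1}{\sqrt{m'}}. \tag{11}$$

The coordinates with rank in $[s,2s)$ have $\ell_2$ norm at most $\sqrt s\,x_s^*$. The coordinates with rank above $m'$ have magnitude at most $\|x\|_1/m'$, and hence $\ell_2$ norm at most $\|x\|_1/\sqrt{m'}$. Summing (11) over the at most $n+1$ values of $s$ gives
$$\|x\|_2\le2(n+1)\sqrt P\,\|A'x\|_2+\big(2n(n+1)P^2+1\big)\frac{\|x\|_1}{\sqrt{m'}} .$$
Since $P=n^c$, this proves the theorem. $\blacksquare$

*Proof of Corollary 3.* This is the standard deduction; compare [KT]. Let $z=x^\sharp-x$, and let $S$ be the set of the $k$ largest coordinates of $x$. From $\|x^\sharp\|_1\le\|x\|_1$ we get $\|z1_{S^c}\|_1\le\|z1_S\|_1+2\sigma_k(x)_1$. Hence
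$$\|z\|_1\le2\sqrt k\,\|z\|_2+2\sigma_k(x)_1.$$
Also $\|Az\|_2\le2\varepsilon$ and $L/\sqrt m\le1/(4\sqrt k)$. Theorem 2 now gives
$$\|z\|_2\le2L\varepsilon+\frac12\|z\|_2+\frac{\sigma_k(x)_1}{2\sqrt k},$$
and the corollary follows. $\blacksquare$

In particular, suppose $x_i^*\le\rho\, i^{-1/p}$ for all $i$, with $0<p<1$, and there is no noise. Then the error is at most $C_p\,\rho\,k^{1/2-1/p}$, where $k=\lfloor m/(16L^2)\rfloor\ge1$. This is the rate proved in [CT] for random measurements, with a larger power of $\log N$, now achieved by a single explicit matrix for all signals.
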